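# A sharp deconfinement transition and a mass gap at every coupling for large finite gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the phase diagram of lattice gauge theory on $\mathbb Z^d$, $d\ge3$, for every sufficiently large finite group, abelian or not. The action is the Wilson action in the regular representation, or in any representation with small character ratios. There is exactly one transition, and it is of first order. Correlations decay exponentially at every coupling, and Wilson loops charged under the centre pass directly from the area law to the perimeter law. For cyclic groups this proves two conjectures of Duncan and Schweinhart for large $q$ in all dimensions. We also obtain a convergent weak-coupling cluster expansion for every finite group, above a threshold that is optimal up to an additive constant.

## 1. Introduction

### 1.1 The model

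Fix $d\ge3$, a finite group $G$ of order $q\ge2$, and a faithful unitary representation $\pi$ with character $\chi$. Put
$$S(g)=\frac{\operatorname{Re}(\chi(1)-\chi(g))}{\min_{g'\ne1}\operatorname{Re}(\chi(1)-\chi(g'))},\qquad \vartheta=\max S-1,\qquad \varphi=e^{-\beta S}.$$
A gauge field assigns $U_e\in G$ to each oriented edge, with $U_{-e}=U_e^{-1}$. We write $U_\gamma$ for the ordered product along a path $\gamma$, and $\mathbb E$ for the uniform average over gauge fields. A plaquette $p$ is *flat* if $U_p=1$.

On a box $\Lambda$, the free measure $\mu^0_\Lambda$ has density proportional to $\prod_{p\subset\Lambda}\varphi(U_p)$. The wired measure $\mu^1_\Lambda$ is $\mu^0_\Lambda$ conditioned on flatness of all plaquettes in the boundary $\partial\Lambda$. The free energy is
$$f(\beta)=\lim|\Lambda|^{-1}\log\mathbb E\prod_{p\subset\Lambda}\varphi(U_p).$$

For a nontrivial irreducible unitary representation $\sigma$, let $W_\gamma=\operatorname{tr}\sigma(U_\gamma)/\dim\sigma$. In a given state, $W(R,T)$ is its expectation for an $R\times T$ rectangle. The correlation length $\xi$ is defined by
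$$e^{-1/\xi}=\lim_n\operatorname{Cov}(W_{\partial p},\overline{W_{\partial p_n}})^{1/n},$$
where $p_n$ is $p$ translated by $n$ in an orthogonal coordinate direction.

The regular representation gives $S=1_{g\neq1}$ and $\vartheta=0$. For $G=\mathbb Z_q$ this is Potts lattice gauge theory.

### 1.2 Previously known results

*All couplings.* Duncan and Schweinhart [7, Conjectures 1 and 2] conjecture the following for Potts lattice gauge theory with $q\ge2$ and $d\ge3$: a single point $\beta_c$ separates the area law from the perimeter law, and $0<\xi<\infty$ for $\beta\ne\beta_c$.

- For large $q$, Kotecký and Shlosman [13] proved that a first-order transition exists.
- The sharp Wilson loop transition for large $q$ is due to Laanait, Messager and Ruiz [14] in $d=4$, and to the same authors with Kotecký [11] in $d=3$.
- In $d=3$ it is proved in [6] for $q=2$, and conditionally for other $q$.
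- The mass gap is proved in [7] for extreme $\beta$, and in further cases in $d=3$.

The sharpness proofs use abelian duality. I know of no such result for $d\ge5$, or for a non-abelian group in any $d\ge3$.

*Extreme couplings.* Small $\beta$ is covered by Osterwalder and Seiler [15]. For abelian $G$ and large $\beta$ there is a vortex expansion [16], which Forsström and Viklund [8] carried out in detail for $\mathbb Z_2$.

For non-abelian $G$, linked vortices interact at arbitrary distance and this expansion fails [1, 3]. In $d=4$, Cao [5] computed Wilson loops to first order, with an additive error that does not decay with the loop size. Adhikari and Cao [1] proved exponential decay in $d=4$ for $\beta\ge114+4\log q$. They state that these theories "do not (as of yet) admit a cluster expansion". An expansion was claimed in [17], but they report being unable to reconstruct its proof.

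### 1.3 Results

Throughout, $\kappa$ is any constant that is sufficiently large in terms of $d$, and $\varepsilon=e^{-\kappa/4}$.

**Theorem A.** There is $\eta=\eta(d,\kappa)>0$ such that the following holds whenever $q\ge1/\eta$ and $\vartheta\log q\le\eta$. There is $\beta_c$ with
$$\Big|\log\big(e^{(1+\vartheta)\beta_c}-1\big)-\tfrac2d\log q\Big|\le\varepsilon$$
such that, with $J_0=(0,\beta_c]$ and $J_1=[\beta_c,\infty)$:

**(a)** $f$ is real analytic on $(0,\infty)\setminus\{\beta_c\}$ and is not differentiable at $\beta_c$.

**(b)** For $\beta\in J_a$, the measures $\mu^a_\Lambda$ converge to a translation-invariant Gibbs state $\mu^a$. For $\beta\ne\beta_c$ it is the only translation-invariant Gibbs state, and its local expectations are analytic in $\beta$.

**(c) Mass gap.** For $\beta\in J_a$ and gauge-invariant functions $F,F'$ of the edges in boxes $X,X'$,
$$|\mu^a(FF')-\mu^a(F)\mu^a(F')|\le e^{2\kappa(|X|+|X'|)}\|F\|_\infty\|F'\|_\infty\, e^{-\kappa\operatorname{dist}(X,X')/12}.$$
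Moreover $0<\xi\le12/\kappa$.

**(d) Area law.** Let $\beta\in J_0$, and let $\sigma$ be nontrivial on the centre of $G$. In $\mu^0$ we have $0<W(R,T)\le e^{-\kappa RT/2}$, and $-\log W(R,T)/(RT)$ has a limit in $(0,\infty)$ as $R,T\to\infty$.

**(e) Perimeter law.** Let $\beta\in J_1$. In $\mu^1$, for every $\sigma$ and some $c=c(\beta,G,\pi,d)>0$,
$$e^{-9\varepsilon\max(R,T)}\le W(R,T)\le e^{-c\max(R,T)}.$$
The ratio $-\log W(R,T)/(R+T)$ has a limit in $(0,\infty)$ along squares. If $\dim\sigma=1$, it has this limit as $R,T\to\infty$ in any manner.

The theorem covers the regular representation of every large finite group. It also covers every nontrivial irreducible representation of $\mathrm{PSL}_2(\mathbb F_\ell)$ for large primes $\ell$, where the character table gives $\vartheta=O(\ell^{-1/2})$.

Taking $G=\mathbb Z_q$ proves both conjectures of [7], in translation-invariant Gibbs states, for all $d\ge3$ and $q\ge q_0(d)$. In $d=4$, duality forces the unique singularity to be the self-dual point, as known from [14].

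**Theorem B.** Let $G$ and $\pi$ be arbitrary, and put $\beta_0=\frac2d\log q+2\kappa3^d$. For $\operatorname{Re}\beta>\beta_0$ the wired partition function is, up to a constant, that of a hard-core polymer gas with a convergent cluster expansion. The free energy extends analytically to this half-plane. For real $\beta>\beta_0$, the conclusions of (b), (c) and (e) hold with $a=1$.

By Theorem A, the coefficient $2/d$ cannot be lowered. We do not treat intermediate couplings for small groups, or continuous groups.

### 1.4 Method

We follow the scheme of Forsström and Viklund [8]. They write the model as a hard-core gas of vortices, and $\log\langle W_\gamma\rangle$ as a difference of two cluster expansions in which only clusters near $\gamma$ survive.

For non-abelian $G$, weights still factorize across the flat boundary of a box [5, 17]. The obstacle identified in [1] is that separability is not a pairwise condition, as the Borromean rings show.

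We group defects into disconnected *tangles*. Their compatibility is pairwise, yet it guarantees that they can be cut out by boxes one at a time. Disconnected contours go back to Fröhlich and Spencer [10], and finest-partition constructions are used for long-range Ising models; see [2]. Our scale function $r$ is chosen so that tangles also have linear diameter.

The second ingredient is a Peierls bound that is uniform over finite groups and uses no duality. We then adapt Zahradník's form of Pirogov–Sinai theory [18, 4] to this geometry.

## 2. Tangles

Distances are $\ell^\infty$, and two sites are adjacent if they are at distance one. For a box $B$, let $B^+$ be the set of sites within distance one of $B$. The *shell* $B^+\setminus B$ is connected. For finite $A$, let $\operatorname{Int}A$ be the union of the finite components of $\mathbb Z^d\setminus A$, and let $V(A)=A\cup\operatorname{Int}A$.

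A finite nonempty set $T$ is *tight* if each of its $d$ coordinate projections is an interval. Then $\operatorname{diam}T\le|T|-1$. For finite nonempty $A$ define
$$r(A)=\max\{|T|:T\subset A\text{ tight}\},\qquad N(A)=\{x:\operatorname{dist}(x,A)\le r(A)\}.$$
Both increase with $A$. We call $N(A)$ the *halo* of $A$. Two sets are *compatible* if
$$\operatorname{dist}(A,A')>\min(r(A),r(A')).$$
A *tangle* is a finite nonempty set with no partition into two or more pairwise compatible sets.

**Lemma 1.** Call the bounding boxes of the maximal tight subsets of $A$ the *boxes of $A$*. They are at mutual distance at least $2$, they cover $V(A)$, and each satisfies $\operatorname{diam}B<r(A)$ and $B^+\subset N(A)$. Also $|V(A)|\le r(A)|A|$.

*Proof.* If the bounding boxes of two tight sets are within distance one, their union is tight. This gives the first claim. The two bounds on $B$ follow from $\operatorname{diam}T\le|T|-1$.

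Each shell avoids all the boxes, so a path through a box can be rerouted along its shell. Hence the complement of the boxes is connected, and the boxes cover $V(A)$.

Moving from a site of $V(A)$ in a fixed coordinate direction, we therefore meet $A$ before leaving the box. This takes fewer than $r(A)$ steps, which gives the last bound. ∎

**Lemma 2.**

1. Every finite set $A$ has a unique partition into pairwise compatible tangles. Every tangle contained in $A$ lies in one part.
2. For a tangle $A$, the halo is connected and $\operatorname{diam}N(A)\le3|A|$.
3. At most $C_d^n$ tangles of size $n$ contain a given site.

*Proof.* (1) Compatibility passes to nonempty subsets. So partitions into pairwise compatible sets are closed under common refinement, and there is a finest one. Its parts are tangles, since otherwise it could be refined. No such partition can split a tangle, which gives the other assertions.

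(2) Join sites of $A$ at distance at most $\ell$, and call the resulting classes $\ell$-components. If there are at least two, then
$$r(A')>\ell\quad\text{for every $\ell$-component }A',\tag{2.1}$$
since otherwise $A'$ and $A\setminus A'$ are compatible. Thus there is only one $r(A)$-component, and $N(A)$ is connected.

Now start from the maximal tight subsets of $A$ and repeatedly merge two incompatible blocks. As $A$ is a tangle, this ends with one block. Each tight subset of $A$ lies in an initial block, so every merger satisfies $r(A'\cup A'')=\max(r(A'),r(A''))$. Also
$$\operatorname{diam}(A'\cup A'')\le\operatorname{diam}A'+\operatorname{diam}A''+\min(r(A'),r(A'')).$$
Hence $\operatorname{diam}+r$ is subadditive under the mergers. This gives $\operatorname{diam}A+r(A)\le2|A|$, and so $\operatorname{diam}N(A)\le3|A|$.

(3) Take a minimum spanning tree of $A$ for the $\ell^\infty$ lengths. The number of its edges longer than $\ell$ is the number of $\ell$-components minus one. By (2.1) this is at most $n/\ell$. Therefore
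$$\sum_e\log|e|\le\sum_{\ell\ge1}\frac n\ell\log\Big(1+\frac1\ell\Big)\le2n.$$
Encode $A$ by a rooted plane tree and the displacement vectors of its edges. These satisfy $\prod_e|e|^{-d-1}\ge e^{-2(d+1)n}$. So the number of codes is at most $4^ne^{2(d+1)n}\big(\sum_{x\ne0}|x|^{-d-1}\big)^{n-1}$. ∎

Say that a tangle $A$ is *inside* a tangle $A'$ if $N(A)\subset\operatorname{Int}A'$.

**Lemma 3.** Being inside is transitive, and it implies compatibility and $r(A)<r(A')$. If $A,A'$ are compatible, $r(A)\le r(A')$, and $A$ is not inside $A'$, then $N(A)\cap V(A')=\emptyset$. In particular $\operatorname{dist}(V(A),V(A'))\ge2$ in that case.

*Proof.* Transitivity follows from $\operatorname{Int}A'\subset N(A')$. If $A$ is inside $A'$, then $r(A)<\operatorname{dist}(A,A')\le r(A')$. In the remaining case $N(A)$ is connected and misses $A'$, so it lies in the infinite component of the complement of $A'$. By Lemma 1, $N(A)$ contains all sites within distance one of $V(A)$. ∎

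## 3. The contour model

### 3.1 Plaquette states

Let $\delta(g)=1_{g=1}$. As in the plaquette random-cluster representation (see [6]), we split the plaquette weight:
$$\varphi=\psi_0+\psi_1+\psi_*,\qquad\psi_0=u,\quad\psi_1=v\delta,\quad\psi_*=h.$$
Here $u$ and $v\ne0$ are constants, and $h$ is a class function invariant under inversion. All may be complex.

If $u\ne0$ we speak of the *two-phase case*. If $u=0$ we omit the state $0$ altogether, and speak of the *one-phase case*. Factors indexed by the phase $0$ are then absent. Set
$$D=\tbinom d2,\qquad z_0=u,\quad z_1=vq^{-2/d},\qquad\lambda_a=z_a^D,\qquad\eta_0=e^{-2\kappa3^d}.$$
In Sections 3 and 4 we assume
$$\|h\|_\infty\le\eta_0\max(|z_0|,|z_1|),\qquad\text{and in the two-phase case}\quad q^{-1/(16d^2)}\le\eta_0.\tag{P}$$

To handle observables we allow *sources*. A source is a box $X$ with a gauge-invariant function $F_X$ of its edges, such that $\|F_X\|_\infty\le e^{-2\kappa|X|}$. Fix a family of sources, possibly empty, with distinct lowest corners. We multiply the Boltzmann weight by $\prod_X(1+F_X)$.

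A *configuration* $\omega$ gives each plaquette a state in $\{0,1,*\}$ and declares some sources active. For $a\in\{0,1\}$, let $\Omega_a$ consist of the configurations with finitely many active sources and finitely many plaquettes not in state $a$. For $\omega\in\Omega_a$ and local gauge-invariant $F$, put
$$I_\omega(F)=\frac{\mathbb E\big[F\prod_{X\text{ active}}F_X\prod_{p\subset\Lambda}\psi_{\omega_p}(U_p)\big]}{\mathbb E\prod_{p\subset\Lambda}\psi_a(U_p)},\qquad\operatorname{wt}(\omega)=I_\omega(1).$$
Here $\Lambda$ is any sufficiently large box. The factorization in the next proof shows that its choice is irrelevant.

A site $x$ is *$b$-correct*, for $b\in\{0,1\}$, if it lies in no active source and all plaquettes in $x+[-1,1]^d$ have state $b$. We call $b$ its *label*. Adjacent correct sites have the same label, because their cubes share a plaquette. The sites that are not correct form the set $\operatorname{Bad}(\omega)$.

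### 3.2 Erasing a box

Suppose that the shell of a box $B$ is $b$-correct in $\omega$. Let $\omega_B\in\Omega_b$ agree with $\omega$ on the plaquettes and sources contained in $B$, with state $b$ and no active source elsewhere. Let $\omega'$ be $\omega$ with $B$ *erased*: plaquettes in $B$ get state $b$, and sources in $B$ are deactivated.

**Lemma 4.** The bad sets of $\omega_B$ and $\omega'$ are $\operatorname{Bad}(\omega)\cap B$ and $\operatorname{Bad}(\omega)\setminus B$, and
$$\operatorname{wt}(\omega)=\operatorname{wt}(\omega_B)\operatorname{wt}(\omega').$$
Suppose further that $b=1$, and that either $\dim\sigma=1$ or the edges of $\gamma$ meeting $B$ form at most one path with ends in the shell. Then
$$I_\omega(W_\gamma)=I_{\omega_B}(W_\gamma)\,I_{\omega'}(W_\gamma),$$
and the first factor depends on $\gamma$ only through those edges.

*Proof.* Every plaquette meeting the shell has state $b$. Every active source lies in $B$ or misses $B^+$. The statement about bad sets follows. If $b=0$, the nonconstant factors inside and outside $B$ involve disjoint sets of edges, and the weight factorizes.

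Let $b=1$. The integrands are gauge invariant and vanish unless $\partial B^+$ is flat. Since $d\ge3$, the complex $\partial B^+$ is simply connected, so its flat fields form one gauge orbit. Up to a constant depending only on $B$, we may therefore set $U=1$ on $\partial B^+$.

The integral then splits into an inner factor, over the edges meeting $B$, and an outer factor. Erasing $B$ changes only the inner factor. The ratio of the two inner factors is $\operatorname{wt}(\omega_B)$, as one sees by applying the same splitting to $\omega_B$.

If $\dim\sigma=1$, then $W_\gamma$ also splits into an inner and an outer factor. If there is one inner path $\alpha$, the inner factor becomes the integral of the matrix $\sigma(U_\alpha)$. Conjugating all inner edges by one group element preserves the weight. So this matrix commutes with $\sigma(G)$, and it is scalar by Schur's lemma.

In both cases the inner parts of $\gamma$ have holonomy $1$ after erasure. The same ratio argument gives the result. ∎

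### 3.3 Contours

A *contour of type $a$*, or *$a$-contour*, is a configuration $\Gamma\in\Omega_a$ whose bad set $\bar\Gamma$ is a tangle. We write $|\Gamma|=|\bar\Gamma|$ and apply the notions of Section 2 to $\Gamma$ through $\bar\Gamma$. Let $\operatorname{Int}_b\Gamma$ be the part of the interior with label $b$.

Every plaquette of $\Gamma$ not in state $a$ has all its vertices in $V(\Gamma)$. A contour with a given bad set is determined by its active sources and its restriction to the cubes $x+[-1,1]^d$, $x\in\bar\Gamma$. By Lemma 2, for large $\kappa$,
$$\sum_{\Gamma:\,x\in N(\Gamma)}e^{-(\kappa/2-1)|\Gamma|}\le1\qquad\text{for every site }x.\tag{3.1}$$

In a finite pairwise compatible family, a contour is *external* if it is inside no other. The family is *$a$-matching* if:

- every external contour has type $a$;
- every other contour has type $b$ when it lies in $\operatorname{Int}_b$ of the innermost contour surrounding it.

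**Lemma 5.** $\Omega_a$ is in bijection with the $a$-matching families, and $\operatorname{wt}(\omega)=\prod\operatorname{wt}(\Gamma)$.

*Proof.* Partition $\operatorname{Bad}(\omega)$ into compatible tangles. Let $A$ be one with least $r$, with ties broken by a fixed order. Its halo contains no bad site outside $A$.

Remove the boxes of $A$ from $N(A)$. By rerouting along shells, what remains is connected. So all the shells are correct, with one label $b$.

Erase the boxes of $A$ one at a time. By Lemma 4 this splits $\omega$ into a $b$-contour $\Gamma$ with $\bar\Gamma=A$ and a configuration $\omega'$ in which $N(A)$ is $b$-correct. Moreover $\operatorname{wt}(\omega)=\operatorname{wt}(\Gamma)\operatorname{wt}(\omega')$.

Conversely, a $b$-contour can be inserted into any configuration in which its halo is $b$-correct. This inverts the erasure, and changes plaquettes and labels only within $V(\Gamma)$.

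We now induct on the number of tangles. At each stage, the label of a correct site is given by the innermost contour surrounding it, and is $a$ if there is none. So the condition for inserting the next contour is exactly the matching condition. ∎

For finite $V$, let $\Omega_a(V)$ consist of those $\omega\in\Omega_a$ whose contours all have their halos in $V$. For an $a$-contour $\Gamma$ define
$$Z_a(V)=\lambda_a^{|V|}\sum_{\omega\in\Omega_a(V)}\operatorname{wt}(\omega),\qquad w(\Gamma)=\frac{\lambda_a^{|V(\Gamma)|}\operatorname{wt}(\Gamma)}{\lambda_0^{|\operatorname{Int}_0\Gamma|}\lambda_1^{|\operatorname{Int}_1\Gamma|}},$$
$$Y(\Gamma)=\lambda_a^{-|V(\Gamma)|}\,w(\Gamma)\,Z_0(\operatorname{Int}_0\Gamma)\,Z_1(\operatorname{Int}_1\Gamma).$$

A contour whose halo lies in a set is compatible with every contour whose bad set avoids that set. So, given the family $\mathcal E$ of external contours, each set $\operatorname{Int}_b\Gamma$ is filled independently by an element of $\Omega_b(\operatorname{Int}_b\Gamma)$. Hence
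$$\sum_{\omega\text{ with external family }\mathcal E}\operatorname{wt}(\omega)=\prod_{\Gamma\in\mathcal E}Y(\Gamma).\tag{3.2}$$

Given a box $\Lambda$, call $\omega\in\Omega_a$ *allowed* if its active sources and its plaquettes not in state $a$ lie in $\Lambda$. For $a=1$ we also require that none of these plaquettes lies in $\partial\Lambda$. The sum of $I_\omega(F)$ over allowed $\omega$ is a constant times the unnormalized integral of $F\prod_{X\subset\Lambda}(1+F_X)$ for $\mu^a_\Lambda$. For $a=1$ this follows by setting $U=1$ on $\partial\Lambda$, as in Lemma 4.

An allowed configuration has its bad set in $\Lambda^+$. If $\bar\Gamma\subset\Lambda^+$, then $\operatorname{Int}\Gamma\subset\Lambda$, so every $\Gamma'$ inside $\Gamma$ has $V(\Gamma')\subset\Lambda\setminus\partial\Lambda$. Thus a configuration is allowed exactly when its external contours are. Also, every $a$-contour inside an allowed contour is allowed.

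### 3.4 The Peierls bound

Multiplying $u,v,h$ by a common positive constant does not change $\operatorname{wt}$ or $Y$. In estimates on $w$ and $Z_a$ we therefore normalize $\max(|z_0|,|z_1|)=1$.

**Lemma 6.** $|w(\Gamma)|\le e^{-2\kappa|\Gamma|}$.

*Proof.* Let $\Gamma$ have type $a$. Call a plaquette *open* if its state is $1$. Call a 3-cube *mixed* if it has both open and non-open faces, and let $M$ be the number of mixed cubes.

Work in a large box. Let $P(\Gamma)$ be the probability, under $\mathbb E$, that all open plaquettes are flat. Let $P(a)$ be the same probability for the constant configuration $a$. Let $\Delta$ be the number of open plaquettes of $\Gamma$ minus that of the constant configuration. We claim that
$$P(\Gamma)/P(a)\le q^{-2\Delta/d-M/(16d^2)}.\tag{3.3}$$

Call one of the $2d$ signed coordinate directions "up". Let $M_\uparrow$ count the vertical 3-cubes with an open top face and a non-open side face. A plaquette shares an edge with fewer than $8d$ others, so we can select at least $M_\uparrow/(8d)$ of these top faces that are pairwise edge-disjoint. In each selected face, mark one edge lying on top of a non-open vertical plaquette.

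Reveal the vertical edges and the bottom layer first. Then reveal the horizontal layers upwards, with the marked edges last in each layer.

The last edge of an open vertical plaquette is its top edge, which is unmarked. The last edge of a selected face is its marked edge. These edges are distinct, and each makes its plaquette flat with conditional probability $1/q$.

For the constant configuration $1$, flatness of the bottom layer and of the vertical plaquettes implies flatness of all plaquettes. So the count is exact in that case, and it is trivially exact for the constant configuration $0$. The bottom layers contribute equally to $P(\Gamma)$ and $P(a)$. Hence
$$P(\Gamma)/P(a)\le q^{-\Delta_\uparrow-M_\uparrow/(8d)},$$
where $\Delta_\uparrow$ is the contribution of vertical plaquettes to $\Delta$.

The average of $\Delta_\uparrow$ over the $2d$ directions is $2\Delta/d$. Every mixed cube has an open face adjacent to a non-open face, so $\sum M_\uparrow\ge M$. Taking the geometric mean proves (3.3).

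Each site is the lowest corner of $D$ plaquettes. Let $n_s$ count the plaquettes in state $s$ whose lowest corner is in $V(\Gamma)$. Then $\Delta=n_1-aD|V(\Gamma)|$, and (3.3) gives
$$|\lambda_a|^{|V(\Gamma)|}\,|\operatorname{wt}(\Gamma)|\le|z_0|^{n_0}|z_1|^{n_1}\,\|h\|_\infty^{n_*}\,q^{-M/(16d^2)}\prod_{X\text{ active}}e^{-2\kappa|X|}.$$
Since $n_b\ge D|\operatorname{Int}_b\Gamma|$, the last three factors bound $|w(\Gamma)|$.

Let $x$ be a bad site outside the active sources. For $d\ge3$, the plaquettes of $x+[-1,1]^d$ are connected through its 3-cubes. So this cube contains a $*$-plaquette or a mixed 3-cube. In the one-phase case it contains a $*$-plaquette. Each such object serves at most $3^d$ sites, and (P) completes the proof. ∎

## 4. Cluster expansion and stability

### 4.1 Polymer estimates

Fix a type $a$, and weights on $a$-contours with $|K(\Gamma)|\le e^{-\kappa|\Gamma|}$. For a finite set $\mathcal P$ of $a$-contours, let $\Xi(\mathcal P)$ be the sum of $\prod K(\Gamma)$ over its pairwise compatible subfamilies. We write $\Xi(V)$ when $\mathcal P=\{\Gamma:N(\Gamma)\subset V\}$.

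We use the theorem of Kotecký and Preiss [12], writing $\not\sim$ for incompatibility. Suppose that $g_1,g_2\ge0$ and that
$$\sum_{\Gamma'\not\sim\Gamma}|K(\Gamma')|e^{g_1(\Gamma')+g_2(\Gamma')}\le g_1(\Gamma)\qquad\text{for all }\Gamma.$$
Then $\Xi(\mathcal P)\ne0$ and
$$\log\Xi(\mathcal P)=\sum_{C\subset\mathcal P}K^T(C),\qquad\sum_{C\not\sim\Gamma}|K^T(C)|e^{\sum_{\Gamma'\in C}g_2(\Gamma')}\le g_1(\Gamma).$$
The sums run over *clusters* $C$, which are the finite sets with connected incompatibility graph. Each $K^T(C)$ is a holomorphic function of the weights in $C$.

If $\Gamma'\not\sim\Gamma$, then $N(\Gamma')$ meets $\bar\Gamma$. So (3.1) verifies the hypothesis with $g_1=|\Gamma|$ and $g_2=\kappa|\Gamma|/2$. It still holds after single sites are added as polymers of weight zero.

Put $\|C\|=\sum_{\Gamma\in C}|\Gamma|$ and $N(C)=\bigcup_{\Gamma\in C}N(\Gamma)$. By Lemma 2, $N(C)$ is connected and has diameter at most $3\|C\|$. If $x\in N(C)$, some bad site of $C$ is within distance $\|C\|$ of $x$. Hence
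$$\sum_{C:\,x\in N(C)}|K^T(C)|e^{\kappa\|C\|/4}\le\sum_{n\ge1}(2n+1)^de^{-\kappa n/4}\le1.\tag{4.1}$$

We record two consequences. First, if two such weight systems agree on all contours whose halo misses a set $A$, then
$$|\log\Xi(V)-\log\Xi'(V)|\le2\varepsilon|A\cap V|.\tag{4.2}$$
Second, let $K$ be translation invariant, and define its *pressure* $s=\sum_{C:\,0\in N(C)}K^T(C)/|N(C)|$. Let $\partial^+V$ be the set of sites outside $V$ adjacent to $V$. Then
$$|s|\le\varepsilon,\qquad\big|\log\Xi(V)-s|V|\big|\le\varepsilon|\partial^+V|,\tag{4.3}$$
because only clusters whose halo meets $\partial^+V$ contribute to the difference.

### 4.2 Truncated weights

Define $K(\Gamma)$ for $a$-contours by induction on $|V(\Gamma)|$. Take $Y(\Gamma)/\Xi_a(\operatorname{Int}\Gamma)$ and project it radially onto the closed disc of radius $e^{-\kappa|\Gamma|}$. Here $\Xi_a$ is formed from the weights already defined. Call $\Gamma$ *untruncated* if the projection changes nothing.

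Suppose that $\mathcal P$ consists of untruncated contours, and contains every $a$-contour inside one of its members. Grouping compatible families by their external contours gives
$$\Xi_a(\mathcal P)=\sum_{\mathcal E\subset\mathcal P}\prod_{\Gamma\in\mathcal E}K(\Gamma)\,\Xi_a(\operatorname{Int}\Gamma)=\sum_{\mathcal E\subset\mathcal P}\prod_{\Gamma\in\mathcal E}Y(\Gamma).\tag{4.4}$$

Call the phase $a$ *stable* if every $a$-contour satisfies
$$|Y(\Gamma)/\Xi_a(\operatorname{Int}\Gamma)|\le e^{-(2\kappa-4)|\Gamma|}.\tag{4.5}$$

In the one-phase case every compatible family is matching. Lemmas 5 and 6 then show that $K=\operatorname{wt}$ and that phase $1$ is stable, for any sources.

In the two-phase case, suppose that the family of sources is translation invariant. Let $s_a$ be the pressure of the truncated $a$-weights, and set
$$f_a=\log|\lambda_a|+\operatorname{Re}s_a,\qquad\bar f=\max(f_0,f_1)\ge-\varepsilon,\qquad\alpha_a=\bar f-f_a.$$
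Each $K(\Gamma)$ is continuous in the parameters, by induction. So is $\alpha_a$, by (4.1).

**Proposition 7.** For all finite $V$ and both $a$,
$$|Z_a(V)|\le e^{\bar f|V|+|\partial^+V|}.\tag{4.6}$$
Every $a$-contour with $\alpha_ar(\Gamma)\le1$ satisfies (4.5). In particular, phase $a$ is stable if $\alpha_a=0$.

*Proof.* Write $\alpha=\alpha_a$. Call an $a$-contour *small* if $\alpha r(\Gamma)\le1$, and *large* otherwise. We induct on $|V|$ for both types at once. The empty set is trivial.

Let $N(\Gamma)\subset V$. Since $\partial^+\operatorname{Int}_b\Gamma\subset\bar\Gamma$, Lemma 6 and the induction hypothesis give
$$|w(\Gamma)Z_0(\operatorname{Int}_0\Gamma)Z_1(\operatorname{Int}_1\Gamma)|\le e^{\bar f|V(\Gamma)|-(2\kappa-2-\varepsilon)|\Gamma|}.\tag{4.7}$$
By (4.3),
$$|\lambda_a|^{|V(\Gamma)|}\,|\Xi_a(\operatorname{Int}\Gamma)|\ge e^{f_a|V(\Gamma)|-2\varepsilon|\Gamma|}.\tag{4.8}$$
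If $\Gamma$ is small, Lemma 1 gives $\alpha|V(\Gamma)|\le|\Gamma|$, and (4.5) follows. If $\alpha=0$, then (3.2), (4.4) and (4.3) give (4.6).

Now let $\alpha>0$. Fix the family $L$ of large external contours, and put $V_L=V\setminus\bigcup_{\Gamma\in L}V(\Gamma)$. By Lemma 3, the remaining external contours form an arbitrary external family of small contours with halos in $V_L$.

An $a$-contour inside a small one is small. So by (4.4) the sum over these families is $\Xi^{\rm sm}(V_L)$, the partition function with all large weights set to zero.

Large contours have $|\Gamma|>1/\alpha$. By (4.1), removing them changes the pressure by at most $e^{-\kappa/(4\alpha)}\le\alpha/2$. Also $|\partial^+V_L|\le|\partial^+V|+\sum_{\Gamma\in L}|\Gamma|$. With (4.3) and (4.7) we obtain
$$|Z_a(V)|\le e^{\bar f|V|+\varepsilon|\partial^+V|}\sum_Le^{-\alpha|V_L|/2}\prod_{\Gamma\in L}e^{-(\kappa+1)|\Gamma|}.\tag{4.9}$$

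To bound this sum, give weight $e^{-\kappa|\Gamma|}$ to large contours and weight zero to small ones. Call the resulting partition function $\Xi^\circ$. Its pressure satisfies $s^\circ\le\min(\varepsilon,\alpha/2)$, again by (4.1). Applying (4.3) twice,
$$e^{s^\circ|V|+\varepsilon|\partial^+V|}\ge\Xi^\circ(V)=\sum_L\prod_{\Gamma\in L}e^{-\kappa|\Gamma|}\Xi^\circ(\operatorname{Int}\Gamma)\ge\sum_Le^{s^\circ(|V|-|V_L|)}\prod_{\Gamma\in L}e^{-(\kappa+1)|\Gamma|}.$$
So the sum in (4.9) is at most $e^{\varepsilon|\partial^+V|}$. This proves (4.6). ∎

## 5. The phase diagram

### 5.1 Checking (P)

For Theorem B, take $u=0$, $v=1$ and $h=\varphi1_{g\ne1}$. Then $\|h\|_\infty\le e^{-\operatorname{Re}\beta}$, so (P) holds for $\operatorname{Re}\beta>\beta_0$. Lemma 5 is the asserted polymer representation, and Section 4.1 gives its convergence. In this case put $J_1=(\beta_0,\infty)$.

For Theorem A, take
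$$u=e^{-(1+\vartheta)\beta},\qquad v=1-u,\qquad h=(\varphi-u)1_{g\ne1}.$$
For $0<\beta\le\log q$ we have $\|h\|_\infty/z_0\le e^{\vartheta\beta}-1\le e^\eta-1$. For $\beta\ge\log q$ we have $\|h\|_\infty/z_1\le2q^{2/d-1}\le2q^{-1/3}$. So for small $\eta$, (P) holds strictly for every $\beta>0$, and hence in a complex neighbourhood of each such $\beta$.

For now define $J_a=\{\beta>0:\alpha_a=0\}$, computed without sources. Section 5.3 shows that these are the intervals in Theorem A.

In both cases $u,v,h\ge0$ for real $\beta$. Thus $\mu^a_\Lambda$ is the marginal of a probability measure on pairs $(\omega,U)$ with $\omega$ allowed.

For $\beta\in J_a$, (3.2) and (4.4) show that the external family $\mathcal E$ of $\omega$ has the same law as that of the hard-core gas with weights $K\ge0$. In particular, for every family $L$,
$$\mathbb P(L\subset\mathcal E)\le\prod_{\Gamma\in L}K(\Gamma)\le\prod_{\Gamma\in L}e^{-\kappa|\Gamma|}.\tag{5.1}$$

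### 5.2 The states and exponential decay

Let $\beta\in J_a$. The covariance bound in (c) is trivial if $X$ meets $X'$, so suppose that they are disjoint. Rescale $F$ and $F'$ to have norms $e^{-2\kappa|X|}$ and $e^{-2\kappa|X'|}$. Introduce the two sources $tF$ and $t'F'$, with $|t|,|t'|\le1$. A tilde will denote quantities with these sources. Fix $x\in X$ and $x'\in X'$.

We first check that all $a$-contours remain untruncated. This is already known in the one-phase case.

In the two-phase case, deactivating the sources shrinks the bad set. By Lemma 2(1) it preserves $\Omega_b(V)$. It is at most four-to-one, and by positivity it does not decrease $|\operatorname{wt}|$. Hence $|\tilde Z_b(V)|\le4Z_b(V)$.

Extend $K$ by zero to contours with active sources. By induction, $\tilde K=K$ on contours whose halo contains neither $x$ nor $x'$. So (4.2) gives $|\log\tilde\Xi_a(V)-\log\Xi_a(V)|\le4\varepsilon$. The bounds (4.7) and (4.8) therefore lose a total factor of at most $16e^{4\varepsilon}$, and no truncation occurs.

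It follows that, for $\Lambda\supset X\cup X'$,
$$\log\mu^a_\Lambda\big((1+tF)(1+t'F')\big)=\sum_{C\text{ allowed}}\big(\tilde K^T(C)-K^T(C)\big).$$
The terms are holomorphic in $(t,t')$. A term depends on $t$ only if $x\in N(C)$, and on $t'$ only if $x'\in N(C)$.

By (4.1) and Cauchy's estimate, the $t$-derivative at the origin converges as $\Lambda\uparrow\mathbb Z^d$. The limit does not depend on the sequence of boxes. As the measures are gauge invariant, they converge to a measure $\mu^a$, which is invariant under all lattice symmetries. It is a Gibbs state, since each $\mu^a_\Lambda$ satisfies the DLR equations away from $\partial\Lambda$.

The mixed derivative at the origin is the covariance. It involves only clusters with $3\|C\|\ge\operatorname{dist}(X,X')$. By (4.1) and Cauchy's estimate, its modulus is at most $e^{-\kappa\operatorname{dist}(X,X')/12}$. Undoing the rescaling gives the bound in (c).

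### 5.3 A single transition

Let $F$ be real, local and gauge invariant. For small real $t$, let $f(\beta,t)$ be the free energy with an extra factor $1+tF_y$ for each translate $F_y$ of $F$. Put $\mathsf e(\mu)=\sum_p\mu(S(U_p))$, summed over the $D$ plaquettes with lowest corner $0$.

The variational principle [9, Chapter 6] says that translation-invariant Gibbs states attain the supremum of entropy minus energy, and that this supremum is the free energy. So every such state $\mu$ at $\beta$ satisfies
$$f(\beta',t)\ge f(\beta,0)-(\beta'-\beta)\,\mathsf e(\mu)+\mu(\log(1+tF)).\tag{5.2}$$
In particular, $-\mathsf e(\mu)$ is a subgradient of the convex function $f$.

Consider the setting of Theorem A. By (5.1) and (3.1), the origin is $a$-correct with probability at least $1-\varepsilon$ when $\beta\in J_a$. Given such an $\omega$, a plaquette at the origin is flat if $a=1$, and has uniformly distributed holonomy if $a=0$. Hence
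$$\mathsf e(\mu^1)\le2D\varepsilon\ \text{ on }J_1,\qquad\mathsf e(\mu^0)\ge D(1-\varepsilon)(1-1/q)\ \text{ on }J_0.$$
By convexity, $\beta\le\beta'$ whenever $\beta\in J_0$ and $\beta'\in J_1$.

The sets $J_0$ and $J_1$ are closed in $(0,\infty)$ and cover it. Also
$$|f_1-f_0-D\log(z_1/z_0)|\le2\varepsilon,\qquad z_1/z_0=(e^{(1+\vartheta)\beta}-1)q^{-2/d}.$$
So $J_0$ contains all small $\beta$, and $J_1$ all large $\beta$. Therefore $J_0=(0,\beta_c]$ and $J_1=[\beta_c,\infty)$ for some $\beta_c$.

At $\beta_c$ we have $f_0=f_1$, which gives its stated location. There $f$ has two different subgradients, so it is not differentiable.

### 5.4 Analyticity and uniqueness

Use all translates of $tF$ as sources. In Theorem A, let $\beta\in J_a\setminus\{\beta_c\}$, so that $\alpha_{1-a}>0$. By continuity this persists for complex $(\beta',t)$ near $(\beta,0)$. There $\alpha_a=0$, and phase $a$ is stable. In Theorem B, stability holds for all $\operatorname{Re}\beta'>\beta_0$ and small $t$.

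In these regions the weights are untruncated, hence holomorphic. By (4.1), so is $s_a$.

For real parameters, with the unnormalized $\lambda_a$ of Section 5.1,
$$f(\beta',t)=\log\lambda_a+s_a.$$
To see this, apply (4.4) to the allowed contours. The constant configuration contributes $u^D=\lambda_0$ per site if $a=0$, and $v^Dq^{-(d-1)}=\lambda_1$ if $a=1$. Boundary clusters and the choice of boundary condition contribute only $O(|\partial\Lambda|)$ to the logarithm.

Thus $f(\beta',t)$ is jointly analytic. By (5.2), every translation-invariant Gibbs state satisfies $\mu(F)=\partial_tf(\beta,0)$. Gibbs states are invariant under local gauge transformations, so these values determine $\mu$. This proves (a), (b) and the corresponding parts of Theorem B.

## 6. Wilson loops

There are no sources in this section. We work in $\mu^a$ with $\beta\in J_a$.

### 6.1 Reflection positivity

We use the reflection argument of [15, 16].

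**Lemma 8.** Let $c(n)$ be either $W(R,n)$, with $W(R,0)=1$, or $\operatorname{Cov}(W_{\partial p},\overline{W_{\partial p_n}})$. Then $c(n)>0$, and $(c(n)/c(0))^{1/n}$ is nondecreasing.

*Proof.* In the first case, let $A_s$ be $\sigma$ of the holonomy along three sides of an $R\times s$ rectangle standing on a lattice hyperplane. In the second, let $A_s$ be the centred plaquette variable at height $s$ above the hyperplane.

In a box symmetric about this hyperplane, the two halves are conditionally independent mirror images. Pair $A_t$ with the adjoint of the reflection of $A_s$, and let the box grow. This shows that $(c(s+t))_{s,t\ge0}$ is positive semidefinite.

In a box symmetric about a half-integer hyperplane, gauge the crossing edges to $1$. The halves then interact through the kernel $\prod_e\varphi(U_eU_e'^{-1})$, with $\delta$ in place of $\varphi$ on a wired boundary.

Expand $\varphi$ in powers of $\chi+\bar\chi$. Every irreducible representation occurs in some tensor power of the faithful representation $\pi$, so all Fourier coefficients of $\varphi$ are strictly positive. Hence $(c(s+t+1))_{s,t\ge0}$ is positive semidefinite too.

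Moreover, $\varphi-c_0\delta$ is positive definite for some $c_0>0$. Replace $\varphi$ by $c_0\delta$ on the $k$ edges on which $A_0$ depends. This bounds $c(1)$ below by a positive constant times
$$\mu^a\big(\|A_0\|^2\,1\{\text{these }k\text{ crossing plaquettes are flat}\}\big).$$
This expectation is positive, because a Gibbs state has full support.

Thus $c(0),c(1)>0$ and $c(n)^2\le c(n-1)c(n+1)$. The lemma follows. ∎

With the covariance bound, Lemma 8 gives $0<\xi\le12/\kappa$. This completes (c).

### 6.2 The area law

Let $a=0$, and let $z$ be central with $\sigma(z)=\zeta\,\mathrm{Id}$, $\zeta\ne1$. Let $\gamma$ bound an $R\times T$ rectangle. Given $\omega$, let $L$ be the family of external contours with $V(\Gamma)\cap\gamma\ne\emptyset$, and put $H=\bigcup_{\Gamma\in L}V(\Gamma)$.

Suppose that the projection of $H$ onto the plane of $\gamma$ misses a site of the filled rectangle. Choose a unit square of the rectangle at that site. Take an integer 1-form $n$ on the plane whose curl is the indicator of this square, and pull it back to $\mathbb Z^d$. Multiply $U_e$ by $z^{n(e)}$ on every edge with both ends in $H\cup\gamma$.

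By Lemma 3, a plaquette not in state $0$ either lies in $H$ or misses $H\cup\gamma$. In both cases its holonomy is unchanged. But $W_\gamma$ is multiplied by $\zeta^{\pm1}$. Hence $I_\omega(W_\gamma)=0$.

Since $d\ge3$, the sets $V(\Gamma)$ and $\bar\Gamma$ have the same projection. So a nonzero contribution requires $\sum_{\Gamma\in L}|\Gamma|\ge(R+1)(T+1)$. By (5.1) and (3.1),
$$W(R,T)\le e^{-\kappa(R+1)(T+1)/2}\prod_{\Gamma:\,N(\Gamma)\cap\gamma\ne\emptyset}\big(1+e^{-\kappa|\Gamma|/2}\big)\le e^{-\kappa(R+1)(T+1)/2+2(R+T)}\le e^{-\kappa RT/2}.$$

By Lemma 8, $-\log W(R,T)/(RT)$ is finite and nonincreasing in each variable. It therefore converges to a limit in $[\kappa/2,\infty)$. This proves (d).

### 6.3 The perimeter law

Let $a=1$. By lattice symmetry we may assume $R\le T$.

*Upper bound.* Condition on all edges except the $T$ edges of one long side. No two of these share a plaquette, so they are conditionally independent. Each has a law that dominates $c$ times the uniform law, for some $c>0$. So the conditional mean of each $\sigma(U_e)$ has operator norm at most $1-c$. Hence $W(R,T)\le e^{-cT}$.

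*Factorization.* Let $Y_\gamma(\Gamma)$ be the sum of $I_\omega(W_\gamma)$ over those $\omega$ whose only external contour is $\Gamma$. Then $|Y_\gamma|\le Y$. By Lemma 4, $Y_\gamma(\Gamma)=Y(\Gamma)$ if $N(\Gamma)$ misses $\gamma$.

Call $\mathcal E$ *good* if $\dim\sigma=1$, or if every $\Gamma\in\mathcal E$ whose halo meets $\gamma$ has $r(\Gamma)\le R$. For good $\mathcal E$ we claim that
$$\sum_{\omega\text{ with external family }\mathcal E}I_\omega(W_\gamma)=\prod_{\Gamma\in\mathcal E}Y_\gamma(\Gamma).\tag{6.1}$$

Take $\Gamma\in\mathcal E$ with least $r$. By Lemma 3, its halo misses $V(\Gamma')$ for every other $\Gamma'\in\mathcal E$. So the shells of its boxes are $1$-correct. Erasing these boxes removes exactly $\Gamma$ and the contours inside it.

A box of diameter less than $R$ meets at most one of each pair of parallel sides of $\gamma$, and so meets $\gamma$ in at most one arc. Thus Lemma 4 applies to every erasure. Induction on $|\mathcal E|$ proves (6.1).

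By (5.1) and (3.1), $\mathcal E$ fails to be good with probability at most $|\gamma|e^{-\kappa R/2}$.

*A second expansion.* Define recursively $K_\gamma(\Gamma)=Y_\gamma(\Gamma)/\Xi_\gamma(\operatorname{Int}\Gamma)$, where $\Xi_\gamma$ is formed from the weights $K_\gamma$. These weights agree with $K$ when the halo misses $\gamma$.

Each side of $\gamma$ has at most $3|\Gamma|$ sites in $\operatorname{Int}\Gamma$. By induction, (4.2) and (4.5),
$$|K_\gamma(\Gamma)|\le K(\Gamma)\,e^{24\varepsilon|\Gamma|}\le e^{-\kappa|\Gamma|}.$$
So Section 4.1 applies to $K_\gamma$, and (4.4) holds with $K_\gamma$ and $Y_\gamma$.

Divide the two partition functions, use (6.1), and let $\Lambda\uparrow\mathbb Z^d$. We obtain
$$\Big|W(R,T)-\exp\Big(-\sum_{x\in\gamma}b_\gamma(x)\Big)\Big|\le2|\gamma|e^{-\kappa R/2},\qquad b_\gamma(x)=\sum_{C:\,x\in N(C)}\frac{K^T(C)-K^T_\gamma(C)}{|N(C)\cap\gamma|}.\tag{6.2}$$
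The error is zero if $\dim\sigma=1$. By (4.1), $|b_\gamma(x)|\le2\varepsilon$.

*Lower bound.* For squares, (6.2) and the positivity in Lemma 8 give
$$W(R,R)\ge e^{-8\varepsilon R}-8R\varepsilon^{2R}\ge e^{-9\varepsilon R}.$$
For $T\ge R$, Lemma 8 then gives $W(R,T)\ge W(R,R)^{T/R}\ge e^{-9\varepsilon T}$.

*The limit.* Suppose that $\gamma$ coincides with a straight line within distance $n$ of $x$. By Lemma 4, the terms of $b_\gamma(x)$ with $3\|C\|<n$ depend only on that oriented line. By (4.1), the other terms contribute at most $2e^{-\kappa n/12}$. Hence there are constants $b',b''$ with
$$\operatorname{Re}\sum_{x\in\gamma}b_\gamma(x)=b'R+b''T+o(R+T)\qquad\text{as }R,T\to\infty.$$

Along squares the error in (6.2) is negligible compared with the main term, so the limit exists. If $\dim\sigma=1$ there is no error, whatever the aspect ratio, and $W(R,T)=W(T,R)$ forces $b'=b''$. The two-sided bounds place the limit in $(0,\infty)$.

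This proves (e), and completes the proofs of Theorems A and B. ∎
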